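\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{TheoremA}{Theorem~A}
\newtheorem*{TheoremB}{Theorem~B}
\newtheorem*{TheoremC}{Theorem~C}
\newtheorem*{TheoremD}{Theorem~D}
\newtheorem*{TheoremE}{Theorem~E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Ob}{\mathbb{O}}
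\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\title[Singularities of sheets]{Singularities of sheets in semisimple Lie algebras and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sheets of a representation are the irreducible components of the loci of constant orbit dimension. Sheets in classical Lie algebras are smooth by a theorem of Im~Hof, whereas a singular sheet in type $G_2$ has long been known. We prove that in any complex semisimple Lie algebra all analytic branches of a sheet are smooth, and that a sheet is smooth exactly when its generalised Springer map is generically a Galois covering. The simple Lie algebras have fourteen singular sheets in all. The key step is that the base of the universal Poisson deformation of a cover of a nilpotent orbit embeds as a closed subvariety of the Slodowy slice.

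As applications we show that Losev's birational sheets are smooth, and that sheets in reductive groups and in symmetric spaces have smooth branches. We also determine the rigid nilpotent orbits of every symmetric space, which classifies its sheets, and we prove that the Dixmier map is injective on every sheet.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sheets and induced orbits}\label{ss:intro-sheets}
All varieties are complex. Let $\g$ be a semisimple Lie algebra with adjoint group $G$. Its \emph{sheets} are the irreducible components of the rank varieties
\[
\g_{(d)}=\{x\in\g\mid \dim Gx=d\}.
\]
The same definition applies to any action of a connected algebraic group. A nilpotent orbit which is a sheet by itself is called \emph{rigid}.

An \emph{induction datum} is a pair $(L,\Ob_L)$, with $L\subseteq G$ a Levi subgroup and $\Ob_L$ a nilpotent orbit in $[\fl,\fl]$. Parabolic induction attaches an adjoint orbit $\Ob_z$ to each element $z$ of the centre $\fz$ of $\fl$. Borho \cite{Bo81} showed that $(L,\Ob_L)\mapsto\bigcup_{z\in\fz}\Ob_z$ is a bijection from the conjugacy classes of data with $\Ob_L$ rigid to the sheets of $\g$. We call $\dim\fz$ the \emph{rank} of the sheet.

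Ambrosio, Carnovale, Esposito, Saunders and Topley \cite{ACEST} recently established this picture for the enhanced and exotic modules, and asked how far it extends to other polar representations. The basic polar representations are the adjoint ones and the isotropy representations of symmetric spaces. Even for these, two questions have lacked a general answer.
\begin{itemize}
\item Which sheets are smooth, and what singularities can occur? This question goes back to the beginnings of the subject \cite{Kr,BK}.
\item Which nilpotent orbits in a symmetric space are rigid? This is the missing input for a classification of its sheets.
\end{itemize}
In this paper we answer both.

\subsection{Slodowy slices and nilpotent covers}\label{ss:intro-slices}
Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$, and put $\Ob=Ge$ and $d=\dim\Ob$. Let $Q$ be the centraliser of the triple in $G$, with Lie algebra $\fq$ and component group $A=Q/Q^\circ\cong G^e/(G^e)^\circ$. The Slodowy slice $\Sigma=e+\g^f$ contains the \emph{Katsylo variety}
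\[
\cK=\Sigma\cap\g_{(d)},
\]
which we give its reduced structure. The group $A$ acts on $\cK$, and the singularities of the sheets through $e$ can be read off from $\cK$, see \cite{Ka}.

Each subgroup $H\le A$ defines a connected equivariant covering $\Ob_H\to\Ob$ with fibre $A/H$. The affine variety $X_H=\Spec\C[\Ob_H]$ has symplectic singularities. By the work of Namikawa it has a universal Poisson deformation, whose base $B_H$ is an affine space.

If $\Ob$ is induced from $(L,\Ob_L)$, then the generalised Springer map restricts over $\Ob$ to one of these coverings. We call the resulting subgroup $H$, defined up to conjugacy, the \emph{subgroup of the datum}, or of the corresponding sheet.

\subsection{Main results}
Our first theorem describes the Katsylo variety. We write $A_x$ for the stabiliser of $x\in\cK$.

\begin{TheoremA}
For every subgroup $H\le A$ there is a canonical closed embedding $B_H\hookrightarrow\cK$. Its image $\cK_H$ is an affine space through $e$ with the following properties.
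\begin{enumerate}
\item $H$ fixes $\cK_H$ pointwise, and $a\cK_H=\cK_{aHa^{-1}}$ for $a\in A$.
\item Every $x\in\cK$ lies in $\cK_{A_x}$. In particular, $\cK=\bigcup_H\cK_H$.
\end{enumerate}
\end{TheoremA}

The idea is as follows. The moment map of the universal deformation produces a morphism $B_H\to\Sigma$. If its differential killed a tangent vector, the corresponding first-order deformation would be trivial on the open orbit of $X_H$. It would then be trivial altogether, which contradicts universality.

We say that a variety has \emph{smooth branches} if its local analytic irreducible components are smooth at every point. Equivalently, its normalisation is smooth and the normalisation map is unramified.

\begin{TheoremB}
Let $S$ be a sheet of $\g$ containing $e$, with subgroup $H\le A$.
\begin{enumerate}
\item $S\cap\Sigma=\bigcup_{a\in A}a\cK_H$. The sheet $S$ has smooth branches, and exactly $[A:N_A(H)]$ of them pass through $e$.
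\item The following are equivalent: $S$ is smooth; $S$ is normal; $S$ is unibranch; $H$ is a normal subgroup of $A$.
\item The singular sheets of the simple Lie algebras are the fourteen sheets in Table~\ref{table}.
\item Every birational sheet of $\g$, in the sense of Losev, is smooth.
\end{enumerate}
\end{TheoremB}

\begin{table}[ht]
\small
\[
\begin{array}{|c|c|c|c|c|c|}\hline
\g&\Ob&L&\Ob_L&H<A&\text{branches at }e\\ \hline
G_2&G_2(a_1)&A_1&0&S_2<S_3&3\\ \hline
F_4&F_4(a_3)&A_2+\widetilde A_1&0&S_3<S_4&4\\
&F_4(a_3)&B_2&0&S_2\times S_2<S_4&3\\ \hline
E_6&D_4(a_1)&A_3+A_1&0&S_2<S_3&3\\ \hline
E_7&D_4(a_1)&D_6&(2^4,1^4)&S_2<S_3&3\\
&E_7(a_5)&A_3+A_1\subset E_6&0&S_2<S_3&3\\ \hline
E_8&D_4(a_1)&E_7&2A_1&S_2<S_3&3\\
&E_7(a_5)&E_7&(A_3+A_1)'&S_2<S_3&3\\
&E_8(a_7)&D_5+A_2&(2^2,1^6)\times0&S_4<S_5&5\\
&E_8(a_7)&A_5+A_1&0&S_3\times S_2<S_5&10\\
&E_8(a_7)&D_6&(2^4,1^4)&S_2\times S_2<S_5&15\\
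&E_8(b_6)&E_6+A_1&(2A_2+A_1)\times0&S_2<S_3&3\\
&E_8(a_6)&A_3+2A_1&0&S_2<S_3&3\\
&E_8(b_5)&A_3+A_1&0&S_2<S_3&3\\ \hline
\end{array}
\]
\caption{The singular sheets. A tilde marks short roots. Each $H$ is a Young subgroup of the symmetric group $A$.}\label{table}
\end{table}

Theorem~A(2) singles out an affine space through each point of $\cK$. This allows us to pass to fixed points of automorphisms, even when they permute the branches.

\begin{TheoremC}
The following varieties have smooth branches:
\begin{enumerate}
\item the sheets of conjugacy classes in a connected reductive group;
\item the intersections $\g_1\cap\g_{(d)}$, where $\g_1$ is an eigenspace of an automorphism of $\g$ of finite order.
\end{enumerate}
\end{TheoremC}

Let $\g=\fk\oplus\fp$ be the decomposition given by an involution $\theta$, and let $K=(G^\theta)^\circ$. For $x\in\fp$ we have $\dim Gx=2\dim Kx$ by \cite{KR}. So Theorem~C(2) shows that the sheets of the $K$-module $\fp$ have smooth branches. We can also classify them.

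\begin{TheoremD}
\begin{enumerate}
\item Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $e,f\in\fp$ and $h\in\fk$. The orbit $Ke$ is rigid in $\fp$ if and only if
\begin{enumerate}
\item[(a)] the normalisation of $\overline{Ge}$ is smooth in codimension two, and
\item[(b)] the centre of $\fq$ is contained in $\fk$.
\end{enumerate}
\item The sheets of $\fp$ are in bijection with the $K$-conjugacy classes of pairs $(\fl,\mathcal O)$, where $\fl$ is the centraliser of a semisimple element of $\fp$, and $\mathcal O$ is a nilpotent orbit in $[\fl,\fl]\cap\fp$ which satisfies \textup{(a)} and \textup{(b)} in $[\fl,\fl]$.
\end{enumerate}
\end{TheoremD}

Both conditions are explicit, see Remark~\ref{rem:explicit}. Finally, the embedding of Theorem~A can be quantised. For a sheet with datum $(L,0)$, the \emph{Dixmier map} sends $\Ob_z$ to the primitive ideal of $U(\g)$ parabolically induced from the character $z$. Section~\ref{sec:dixmier} recalls its definition for an arbitrary sheet.

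\begin{TheoremE}
\begin{enumerate}
\item Each $B_H$ embeds as a closed subvariety of the variety of one-dimensional representations of the finite $W$-algebra $U(\g,e)$.
\item For every sheet $S$ of $\g$, the Dixmier map $S/G\to\operatorname{Prim}U(\g)$ is well defined and injective.
\end{enumerate}
\end{TheoremE}

Published tables are used for Theorem~B(3) and, through Table~\ref{table}, for Theorem~E(2) in the case of a singular sheet. The other theorems are proved uniformly. For automorphisms of order greater than two, Theorem~C(2) concerns the dimension of $G$-orbits, not of $(G^\theta)^\circ$-orbits. We make no claim about the sheets of a general polar representation, or about positive characteristic.

\subsection{Survey of some related works}
Smoothness of sheets in type $A$ is due to Kraft and Luna and to Peterson; see \cite{Kr,Bon}. Im~Hof \cite{IH} proved it in all classical types by explicit calculation. Since $A$ is abelian in those types, Theorem~B(2) gives a new proof. The singular sheet in type $G_2$ goes back to Peterson and Slodowy. To our knowledge, Bulois has announced computer calculations on singular sheets in exceptional types. We know of no published account and do not use them.

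Parametrisations $\fz\to S\cap\Sigma$ like the one in Proposition~\ref{prop:induced} go back to Katsylo \cite{Ka} and Im~Hof. The closest precursor of this paper is Losev's \cite{Lo22}. He related induction to Namikawa's theory, introduced birational sheets, and proved that they are smooth up to a bijective normalisation. Ambrosio \cite{Am} treated their group analogues. The new point here is that $B_H\to\Sigma$ is an embedding.

Premet--Topley \cite{PT} and Topley \cite{To} studied $\cK$ and its quantisation, with complete results in classical types. Injectivity of the Dixmier map in type $A$ is due to Borho--Jantzen \cite{BJa}. For the Dixmier map on a sheet in other types see \cite{Bo99,BJo}, and for its global version see \cite{Lo22}.

Sheets in groups were introduced in \cite{CE}. The reduction of their local geometry to Lie algebras, which we use for Theorem~C(1), is due to Ambrosio--Carnovale--Esposito \cite{ACE}. For Jordan classes in graded Lie algebras see \cite{CES}. Bulois \cite{Bu} described the sheets and rigid orbits of symmetric pairs of type $A$, and deduced smoothness for classical pairs from Im~Hof's theorem by taking fixed points. Bulois--Hivert \cite{BH} reduced the classification of sheets of any symmetric pair to that of rigid orbits.

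\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}

\subsection{Notation and conventions}
We keep the notation of Section~\ref{ss:intro-slices}. We identify $\g$ with $\g^*$ by the Killing form, and write $\kappa(x)=(x,x)$. Superscripts denote centralisers or fixed points, and $\fz(\fq)$ is the centre of $\fq$.

Having smooth branches passes to unions of irreducible components. This property, and the number of branches at a point, can be checked after pulling back along a smooth morphism or an analytic submersion.

Suppose that $\C^\times$ acts on an affine space with positive weights, and that a finite group of automorphisms commutes with this action. Choosing an invariant space of homogeneous generators for the coordinate ring linearises both actions. Hence the fixed locus is an affine space, whose tangent space at the origin is the space of fixed tangent vectors.

\subsection{The slice and the covers}
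Let $\gamma$ be the cocharacter of $G$ with differential $h$. The Kazhdan action $t*x=t^2\Ad\gamma(t)^{-1}x$ commutes with $Q$ and contracts $\Sigma$ to $e$. Its weights on $T_e\Sigma=\g^f$ are at least $2$, and the subspace of weight $2$ is $\fq$. The action map $G\times\Sigma\to\g$ is smooth and $\Sigma\cap\overline\Ob=\{e\}$, see \cite{Sl,GG}. In particular, an orbit which meets $\Sigma$ does so transversally and has dimension at least $d$.

For $H\le A$ let $G_H\subseteq G^e$ and $Q_H\subseteq Q$ be its preimages. Thus $\Ob_H=G/G_H$, with base point $e_H$. Put $R_H=\C[\Ob_H]$. The variety $X_H=\Spec R_H$ is the normalisation of $\overline\Ob$ in the function field of $\Ob_H$, and $\Ob_H\subseteq X_H$ is the preimage of $\Ob$.

The action of $t\in\C^\times$ on $\Ob$ by $t^2$ lifts uniquely to $\Ob_H$. This gives a non-negative grading on $R_H$, with $\C$ in degree $0$ and the image of $\g$ in degree $2$. The Poisson bracket has degree $-2$. The variety $X_H$ has symplectic, and in particular rational, singularities \cite{Br,Lo21}.

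\subsection{Poisson deformations}
Let $C$ be a finitely generated non-negatively graded commutative algebra with $C_0=\C$. A \emph{graded Poisson deformation} of $X_H$ over $\Spec C$ is a non-negatively graded $C$-algebra $\cR$, free over $C$, with a $C$-linear Poisson bracket of degree $-2$, together with a graded Poisson isomorphism $\cR/C_+\cR\cong R_H$.

\begin{theorem}[Namikawa {\cite{Na1,Na2}}; see also {\cite[\S2]{Lo22}}]\label{thm:namikawa}
There is a graded Poisson deformation $p\colon\cX\to B_H$ of $X_H$ with the following properties.
\begin{enumerate}
\item Every graded Poisson deformation of $X_H$ is isomorphic to the pull-back of $\cX$ along a unique graded morphism to $B_H$.
\item A non-zero vector in $T_0B_H$ defines a non-trivial Poisson deformation of $X_H$ over $\C[\delta]/(\delta^2)$.
\item $B_H=\fP/W$, where $\fP$ is a vector space of weight $2$ and $W$ is a finite reflection group. In particular, $B_H$ is an affine space with even weights. Moreover $\fP^W\cong H^2(X_H^{\rm reg},\C)$, and $W$ is trivial if and only if $X_H$ is smooth in codimension two.
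\end{enumerate}
\end{theorem}

\subsection{Induction}\label{ss:induction}
Let $(L,\Ob_L)$ be an induction datum. Choose a parabolic subgroup $P$ with Lie algebra $\fl\oplus\fu$, and let $X_L$ be the normalisation of $\overline{\Ob}_L$. Then $\fz\times X_L\times\fu$ is the normalisation of the $P$-variety $\fz+\overline{\Ob}_L+\fu$. Put
\[
\cY=G\times^P(\fz\times X_L\times\fu),
\]
and let $\mu\colon\cY\to\g$ be the natural proper map. We use the following facts from \cite{LS,Bo81} and \cite[\S4]{Lo22}.

The variety $\cY$ is flat and Poisson over $\fz$, with moment map $\mu$. Scaling by $t^2$ lifts to $\cY$, and the bracket has degree $-2$. The image of the fibre $\cY_z$ is the closure of a single orbit $\Ob_z$, whose elements have semisimple part conjugate to $z$. The preimage of $\Ob_z$ in $\cY_z$ is the dense $G$-orbit of $\cY_z$. It covers $\Ob_z$ with finite degree, which we denote by $\deg(z)$. In particular, $\dim\Ob_z$ is independent of $z$. Finally,
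\begin{equation}\label{eq:generic}
\Ob_z=G(z+\Ob_L)\quad\text{and}\quad\deg(z)=1\qquad\text{if }\g^z=\fl .
\end{equation}

If $\Ob_0=\Ob$, the choice of a point of $\cY_0$ over $e$ identifies the dense orbit with some $\Ob_H$. This is the subgroup $H$ of the datum.

\section{Universal deformations inside the Slodowy slice}

In this section we fix $H\le A$ and write $R=R_H$ and $B=B_H$.

\subsection{The moment map}

\begin{lemma}\label{lem:moment}
Let $\cR$ be a graded Poisson deformation of $X_H$ over $\Spec C$, with $C_1=0$. The Lie algebra homomorphism $\g\to R_2$ lifts uniquely to $\g\to\cR_2$. The lift is the comoment map of a $C$-linear action of $G$ on $\cR$.
\end{lemma}

\begin{proof}
The kernel of $\cR_2\to R_2$ is $C_2$, which is central. As $\g$ is semisimple, the lift exists and is unique. It makes $\g$ act by $C$-linear derivations which preserve the finite-dimensional graded pieces. By complete reducibility $\cR\cong C\otimes R$ as a $\g$-module, so the action integrates to $G$.
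\end{proof}

The universal deformation thus has a $G$-equivariant Poisson map $\mu\colon\cX\to\g$. Since $R$ is finite over $\C[\g]$, the graded Nakayama lemma shows that $(\mu,p)\colon\cX\to\g\times B$ is finite. Each fibre $\cX_b$ is integral of dimension $d$, because $\C[\cX_b]$ has a filtration with associated graded algebra $R$.

\begin{proposition}\label{prop:section}
The scheme $Z=\mu^{-1}(\Sigma)$ is isomorphic to $(A/H)\times B$, as a $Q$-scheme over $B$. Let $s\colon B\to Z$ be the section through $e_H$, and put
\[
\eps_H=\mu\circ s\colon B\longrightarrow\Sigma .
\]
Then $\eps_H$ is equivariant for the Kazhdan action on $\Sigma$. For $b\in B$ and $x=\eps_H(b)$ we have:
\begin{enumerate}
\item $x\in\cK$, and $x$ is fixed by $Q_H$;
\item $\mu(\cX_b)=\overline{Gx}$ and $Gx\cap\Sigma=Ax$;
\ite the fibre of $\cX_b$ over $x$ has $[A_x:H]$ points.
\end{enumerate}
\end{proposition}

\begin{proof}
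Let $y\in Z$ lie over $b$. Then $d\ge\dim Gy\ge\dim G\mu(y)\ge d$. Therefore $Gy$ is open and dense in $\cX_b$, and it is a finite covering of the $d$-dimensional orbit $G\mu(y)$. It follows that the flat morphism $p$ is smooth at $y$, and that $d_y\mu$ maps $T_y\cX_b$ isomorphically onto a complement of $\g^f$. Hence $Z\to B$ is \'etale.

The action $t*y=\gamma(t)^{-1}(t\cdot y)$ of $\C^\times$ on $\cX$ preserves $Z$. It covers the Kazhdan action on $\Sigma$ and the given action on $B$. The resulting grading of $\C[Z]$ is bounded below, since $Z$ is finite over $\Sigma\times B$. The fibre of $Z$ over $0\in B$ is the finite set $A/H\subseteq\Ob_H$. So $Z\to B$ is finite, by the graded Nakayama lemma. As $B$ is simply connected, $Z\cong(A/H)\times B$.

The group $\C^\times$ preserves each component of $Z$, while $Q$ acts over $B$ and permutes the components as it permutes $A/H$. Thus $\mu(aH,b)=a\,\eps_H(b)$. All the assertions follow from this formula and the first paragraph.
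\end{proof}

We define $\cK_H=\eps_H(B_H)$. By the uniqueness of the universal deformation and of its moment map, this set involves no choices. Consequently
\begin{equation}\label{eq:transport}
\phi(\cK_H)=\cK_{\phi(H)}
\end{equation}
for every automorphism $\phi$ of $\g$ which fixes $e$, $h$ and $f$.

\subsection{The embedding}

\begin{theorem}\label{thm:embedding}
The morphism $\eps_H\colon B_H\to\Sigma$ is a closed embedding.
\end{theorem}

\begin{proof}
The map $\C[\Sigma]\to\C[B]$ is a homomorphism of positively graded algebras. It is therefore enough to show that the differential of $\eps_H$ at $0$ is injective.

Let $D=\Spec\C[\delta]/(\delta^2)$, and let $D\to B$ be a tangent vector at $0$ killed by this differential. Let $\cX_D$ be the pull-back of $\cX$, and let $\cU\subseteq\cX_D$ be the open subscheme with underlying space $\Ob_H$. It is smooth over $D$. The section $s$ restricts to $s_D\colon D\to\cU$, and by assumption $\mu\circ s_D$ is the constant morphism with value $e$.

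Consider the $D$-morphism $\alpha\colon G\times D\to\cU$ obtained by acting on $s_D$. Its source and target are flat over $D$, and its closed fibre is $G\to G/G_H$. So $\alpha$ is smooth and surjective. By equivariance, $\mu\circ\alpha$ is the projection to $G$ followed by $g\mapsto ge$. Faithful flatness of $\alpha$ now shows that $\mu|_{\cU}$ factors scheme-theoretically through $\Ob$. We obtain a Poisson morphism
\[
(\mu,p)\colon\cU\longrightarrow\Ob\times D .
\]
It is \'etale, since its closed fibre is $\Ob_H\to\Ob$. \'Etale morphisms lift uniquely over nilpotent thickenings, so there is an isomorphism $\cU\cong\Ob_H\times D$ over $\Ob\times D$ which is the identity modulo $\delta$. It is a Poisson isomorphism, because a bracket extends uniquely along an \'etale morphism.

Restriction of functions to $\cU$ gives a Poisson homomorphism
\[
\C[\cX_D]\longrightarrow\Gamma(\cU,\mathcal O)=R\otimes\C[\delta]/(\delta^2).
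\]
Both sides are flat over $D$, and the map is the identity of $R$ modulo $\delta$. Hence it is an isomorphism, and the deformation $\cX_D$ is trivial. The tangent vector is zero by Theorem~\ref{thm:namikawa}(2).
\end{proof}

\section{Local study of sheets}

\subsection{Induced families}
We now compare the universal deformation with the families of Section~\ref{ss:induction}.

\begin{proposition}\label{prop:induced}
Let $(L,\Ob_L)$ be a datum which induces $\Ob$, with subgroup $H$. There is a finite $\C^\times$-equivariant morphism $\eps_L\colon\fz\to\cK_H$, where $\fz$ has weight $2$, such that for all $z\in\fz$
\[
\eps_L(z)\in\Ob_z\qquad\text{and}\qquad[A_{\eps_L(z)}:H]=\deg(z).
\]
\end{proposition}

\begin{proof}
The Stein factorisation of $\cY_0\to\overline\Ob$ gives a proper birational map $\cY_0\to X_H$. Both varieties have rational singularities. So $\C[\cY_0]=R_H$ and $H^i(\cY_0,\mathcal O)=0$ for $i>0$. The gradings and brackets on the two algebras agree, since they are lifted from $\Ob$.

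For a linear subspace of $\fz$, the cohomology groups of the structure sheaf of its preimage in $\cY$ are finitely generated graded $\C[\g]$-modules. Cut by one linear coordinate at a time and apply the graded Nakayama lemma. We find that all the higher groups vanish, and that the coordinates of $\fz$ form a regular sequence in $\C[\cY]$ with quotient $R_H$. Thus $\C[\cY]$ is a graded Poisson deformation of $X_H$ over $\fz$.

Theorem~\ref{thm:namikawa}(1) gives a graded morphism $c\colon\fz\to B_H$ and an isomorphism $\Spec\C[\cY]\cong\cX\times_{B_H}\fz$. This isomorphism matches the moment maps, by Lemma~\ref{lem:moment}. Put $\eps_L=\eps_H\circ c$.

The morphism $\cY\to\Spec\C[\cY]$ is proper and surjective with connected fibres. Hence $\mu(\cX_{c(z)})=\overline{\Ob}_z$, and the fibre of $\cX_{c(z)}$ over a point of $\Ob_z$ has $\deg(z)$ elements. The two formulas now follow from Proposition~\ref{prop:section}. Finally, $\eps_L$ is finite, because its composite with the adjoint quotient is the finite map $\fz\to\g/\!/G$.
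\end{proof}

\begin{proof}[Proof of Theorem~A]
The embedding is Theorem~\ref{thm:embedding}. Part (1) follows from Proposition~\ref{prop:section}(1) and \eqref{eq:transport}.

Let $x\in\cK$ have Jordan decomposition $x_s+x_n$, and take the datum $(G^{x_s},G^{x_s}x_n)$. Then $Gx=\Ob_{x_s}$ and $\deg(x_s)=1$ by \eqref{eq:generic}. The set $\mu(\cY)$ is closed and stable under $G$ and under scalars, so it contains $e=\lim_{t\to0}t*x$. Its nilpotent elements form $\overline{\Ob}_0$, and $\dim\Ob_0=d$. Hence $\Ob_0=\Ob$.

Let $H$ be the subgroup of the datum. By Proposition~\ref{prop:induced}, the point $x'=\eps_L(x_s)$ lies in $\cK_H\cap Gx$ and has stabiliser $H$. By Proposition~\ref{prop:section}(2) we have $x=ax'$ for some $a\in A$. Therefore $x\in\cK_{aHa^{-1}}=\cK_{A_x}$.
\end{proof}

\subsection{The smoothness criterion}
We recall Losev's definition \cite[\S4]{Lo22}. A nilpotent orbit is \emph{birationally rigid} if it is not induced with $\deg(0)=1$ from a proper Levi subgroup. A \emph{birational sheet} is the union of the orbits $\Ob_z$ with $\deg(z)=1$, for a datum in which $\Ob_L$ is birationally rigid. It is shown there that birational sheets are locally closed and partition $\g$, and that for such a datum $\fP\cong\fz$.

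\begin{proof}[Proof of Theorem~B\textup{(1), (2)} and \textup{(4)}]
Let $(L,\Ob_L)$ be the datum of $S$. Proposition~\ref{prop:induced} gives $S\subseteq G\cK_H$. The latter set is irreducible and contained in $\g_{(d)}$, so
\begin{equation}\label{eq:sheet}
S=G\cK_H,\qquad S\cap\Sigma=\bigcup_{a\in A}a\cK_H=\bigcup_{a\in A}a\,\eps_L(\fz).
\end{equation}
Comparing dimensions, we get $\cK_H=\eps_L(\fz)$. By \eqref{eq:generic}, the general point of $\cK_H$ has stabiliser exactly $H$. Together with \eqref{eq:transport}, this shows that $a\cK_H=\cK_H$ if and only if $a\in N_A(H)$.

Thus $S\cap\Sigma$ is a union of $[A:N_A(H)]$ distinct affine spaces of the same dimension, all containing $e$. The morphism $G\times(S\cap\Sigma)\to S$ is smooth, being a base change of $G\times\Sigma\to\g$, and it is surjective. This proves (1). If $H$ is normal, then $S\cap\Sigma=\cK_H$ and $S$ is smooth. Otherwise $S$ is not unibranch at $e$. This proves (2).

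Now let $S'$ be a birational sheet whose datum induces $\Ob$, with subgroup $H$. Since $\dim\fz=\dim B_H$, the finite map $\eps_L\colon\fz\to\cK_H$ is surjective. Proposition~\ref{prop:induced} gives
\[
S'\cap\Sigma=\coprod_{H'}\ \{x\in\cK_{H'}\mid A_x=H'\},
\]
where $H'$ runs over the conjugates of $H$. Each piece is open in an affine space. Each is also closed in the union, being the fixed locus of $H'$ in it. So $S'\cap\Sigma$ is smooth, and hence so is $S'$.
\end{proof}

By \eqref{eq:sheet}, distinct sheets through $e$ have non-conjugate subgroups.

\subsection{Tangent spaces}

\begin{lemma}\label{lem:tangent}
\begin{enumerate}
\item The subspace of weight $2$ in $T_e\cK_H$ is $\fz(\fq)^H$. It is all of $T_e\cK_H$ if and only if $X_H$ is smooth in codimension two.
\item Suppose that $H=A$, or that $H$ is the subgroup of a sheet. If $T_e\cK_H\ne\fz(\fq)^H$, then $d_e\kappa$ does not vanish on $T_e\cK_H$.
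\end{enumerate}
\end{lemma}

\begin{proof}
(1) The subspace of weight $2$ lies in $\fq^{Q_H}=\fz(\fq)^H$. By Theorems~\ref{thm:namikawa}(3) and \ref{thm:embedding}, it has the dimension of $H^2(X_H^{\rm reg},\C)$. The complement of $\Ob_H$ in $X_H^{\rm reg}$ has codimension at least two and $G$ is semisimple, so
\[
H^2(X_H^{\rm reg},\C)\cong H^2(G/G_H,\C)\cong(\fq^*)^{Q_H}.
\]
This gives equality. Other weights occur exactly when $W\ne1$.

(2) Choose homogeneous coordinates on $\cK_H$, and let $\ell_1,\dots,\ell_r$ be those of weight $2$. By hypothesis they all vanish at some point $x\ne e$ of $\cK_H$. There is a datum with subgroup $H$ such that $x=\eps_L(z)$ for some $z\in\fz$. For $H=A$ this follows from the proof of Theorem~A, and for a sheet it follows from $\cK_H=\eps_L(\fz)$. Note that $z\neq0$.

Suppose that $d_e\kappa$ vanishes on $T_e\cK_H$. Since $\kappa$ has weight $4$, its restriction to $\cK_H$ is then a quadratic form in the $\ell_i$. So $\kappa|_\fz=\kappa\circ\eps_L$ is a quadratic form in the linear forms $\ell_i\circ\eps_L$, all of which vanish at $z$. This contradicts the non-degeneracy of the Killing form on $\fz$.
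\end{proof}

\begin{lemma}\label{lem:meet}
Let $S$ be a smooth sheet of positive rank through $e$, with datum $(L,\Ob_L)$ and subgroup $H$. Suppose that $\fz(\fq)=0$, or that $N_G(L)$ fixes a non-zero vector in $\fz$. Then $\dim(\cK_H\cap\cK_A)>0$.
\end{lemma}

\begin{proof}
As $S$ is smooth, $A$ acts on $\cK_H$. Its fixed points lie in $\cK_A$ by Theorem~A(2), so we must show that the fixed locus has positive dimension. If $\fz(\fq)=0$, then $d_e\kappa$ is a non-zero $A$-invariant linear form on $T_e\cK_H$ by Lemma~\ref{lem:tangent}(2), and we are done.

For the second case let $a\in A$. If $\g^z=\fl$, then $a\,\eps_L(z)=\eps_L(z')$ for some $z'\in\fz$ conjugate to $z$. Comparing dimensions gives $\g^{z'}=\fl$, so $z'=wz$ for some $w$ in the finite group $N_G(L)/L$. Since $\fz$ is irreducible, a single $w$ satisfies $a\circ\eps_L=\eps_L\circ w$ on all of $\fz$. Hence $A$ fixes the image of $\fz^{N_G(L)}$ under the finite map $\eps_L$.
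\end{proof}

\subsection{The singular sheets}
We take component groups, weighted Dynkin diagrams and the types of the algebras $\fq$ from \cite[\S13.1]{Car}. The data of the sheets through a given nilpotent orbit are listed in \cite{dGE}. The subgroups $H$ of induction data are determined in \cite{We}. We quote them in two places only: to name the subgroups of $S_4$ and $S_5$ in Table~\ref{table}, and to distinguish the two sheets in case (iii) below.

\begin{proof}[Proof of Theorem~B\textup{(3)}]
Let $\g$ be simple. The group $A$ is abelian unless $\Ob$ is one of the eleven orbits in Table~\ref{table}, or the orbit $D_4(a_1)+A_1$ in $E_8$, which is rigid. So a singular sheet contains one of those eleven orbits.

The group $S_3$ has a single conjugacy class of non-normal subgroups. Thus an orbit with $A=S_3$ lies in at most one singular sheet, and such a sheet has $H=S_2$.

If $e$ is even, then $G^e$ lies in the Jacobson--Morozov parabolic, so the datum $(G^h,0)$ has subgroup $A$. Its sheet $S_0=G\cK_A$ is smooth, of rank equal to the number of non-zero labels in the weighted Dynkin diagram. The orbits $F_4(a_3)$ and $E_8(a_7)$ are even, and lie in three and four sheets respectively. Those other than $S_0$ appear in the table.

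It remains to show that every sheet $S$ in the table is singular.

(i) Let $\Ob$ be $G_2(a_1)$, $F_4(a_3)$, $E_8(a_7)$, or $D_4(a_1)$ in $E_6$, $E_7$ or $E_8$. These orbits are even with one non-zero label, so $\cK_A$ is a line. We have $\fz(\fq)=0$ except in $E_6$. In $E_6$, the group $N_G(L)/L$ for $L$ of type $A_3+A_1$ is generated by one reflection of the plane $\fz$, see \cite{Ho}. If $S$ were smooth, Lemma~\ref{lem:meet} would give $\cK_A\subseteq\cK_H$. Then $S=S_0$, which is not the case.

(ii) Let $\Ob=E_8(b_6)$. Here $\fq=0$, the sheet $S$ has rank one, and $S_0$ has rank two. If $S$ were smooth, Lemma~\ref{lem:meet} would give $\cK_H\subseteq\cK_A$, so that $S\subsetneq S_0$. This is impossible.

(iii) Let $\Ob=E_7(a_5)$ in $E_8$. Here $\fq$ has type $A_1$, and $\Ob$ lies in two sheets of rank one. If one of them is smooth, then by Lemma~\ref{lem:meet} it is contained in the irreducible set $G\cK_A$. It therefore equals $G\cK_A$ and has subgroup $A$. So exactly one of the two sheets is singular. The datum with subgroup $A$ is $(E_6+A_1,3A_1\times0)$, see \cite{Fu,We}, and the other one is in the table.

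(iv) In the three remaining cases $L$ lies in a Levi subgroup $M$ of type $E_6$ or $E_6+A_1$. The sheet $S_M$ of $\fm$ with datum $(L,0)$ is singular by (i). It is stable under translation by the centre of $\fm$, so it is singular at some point of the open set
\[
\fm^\circ=\{y\in\fm\mid\ad y\text{ is invertible on }\g/\fm\}.
\]
The action map $G\times\fm^\circ\to\g$ is smooth, and $\g^y=\fm^y$ for $y\in\fm^\circ$. Hence $G\times(S_M\cap\fm^\circ)$ is an irreducible component of the preimage of $S$, and $S$ is singular.
\end{proof}

\section{Groups, gradings and symmetric spaces}

\subsection{Conjugacy classes}
By Theorem~B(1), the rank varieties of every reductive Lie algebra have smooth branches.

\begin{proof}[Proof of Theorem~C\textup{(1)}]
Let $\mathsf G$ be connected reductive, let $su$ be the Jordan decomposition of an element, and let $\fm$ be the Lie algebra of $\mathsf G^s$. For $y$ in a small neighbourhood of $0$ in $\fm$, the map $(g,y)\mapsto g\,s\exp(y)\,g^{-1}$ is a submersion, and the centraliser of $s\exp(y)$ has Lie algebra $\fm^y$. This map therefore pulls a rank variety of $\mathsf G$ back to the product of $\mathsf G$ with an open part of a rank variety of $\fm$. Its image contains $su$, because $\log u$ has conjugates under $\mathsf G^s$ arbitrarily close to $0$.
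\end{proof}

\subsection{Fixed points on the Katsylo variety}
Let $\theta$ be an automorphism of $\g$ of finite order, let $\g_1$ be its eigenspace for an eigenvalue $\zeta$, and put $G_0=(G^\theta)^\circ$. A nilpotent $e\in\g_1$ lies in an $\mathfrak{sl}_2$-triple with $\theta h=h$ and $\theta f=\zeta^{-1}f$. The linear map $\sigma=\zeta^{-1}\theta$ preserves $\Sigma$ and $\cK$, and commutes with the Kazhdan action. Taking $\zeta$-eigenspaces in $\g=[\g,e]\oplus\g^f$ and using the contraction, we see that $G_0\times\Sigma^\sigma\to\g_1$ is smooth. Hence so is
\begin{equation}\label{eq:gradedslice}
G_0\times\cK^\sigma\longrightarrow\g_1\cap\g_{(d)}.
\end{equation}

Choose $t$ with $t^2=\zeta^{-1}$ and put $\phi=\Ad\gamma(t)\circ\theta$. This automorphism fixes $e$, $h$ and $f$, and $\sigma x=t*\phi(x)$ for $x\in\Sigma$.

\begin{proposition}\label{prop:fixed}
If $\phi(H)=H$, then $\sigma$ preserves $\cK_H$ and $\cK_H^\sigma$ is an affine space through $e$. Moreover
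\[
\cK^\sigma=\bigcup_{\phi(H)=H}\cK_H^\sigma .
\]
\end{proposition}

\begin{proof}
We have $\sigma\cK_H=\cK_{\phi(H)}$ by \eqref{eq:transport}, which gives the first assertion. Since the Kazhdan action commutes with $Q$, we also have $A_{\sigma x}=\phi(A_x)$. So the stabiliser of a point $x\in\cK^\sigma$ is $\phi$-stable, and $x\in\cK_{A_x}$ by Theorem~A(2).
\end{proof}

\begin{proof}[Proof of Theorem~C\textup{(2)}]
At a nilpotent point the claim follows from \eqref{eq:gradedslice} and Proposition~\ref{prop:fixed}. This extends to reductive Lie algebras, since the centre only contributes a linear factor.

For an arbitrary $x=x_s+x_n\in\g_1$, the subalgebra $\fm=\g^{x_s}$ is $\theta$-stable. The map
\begin{equation}\label{eq:luna}
G_0\times(\fm\cap\g_1)\longrightarrow\g_1,\qquad(g,y)\longmapsto g(x_s+y),
\end{equation}
is smooth at $(1,x_n)$, and $\g^{x_s+y}=\fm^y$ for $y$ near $x_n$. This reduces the claim at $x$ to the claim for $\fm$ at $x_n$.
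\end{proof}

\subsection{Rigid orbits in symmetric spaces}
We now take $\theta$ to be an involution and $\zeta=-1$.

\begin{proof}[Proof of Theorem~D]
(1) The rank varieties of $\fp$ are its intersections with those of $\g$. By \eqref{eq:gradedslice}, the orbit $Ke$ is rigid if and only if $\{e\}$ is a component of $\cK^\sigma$. By Proposition~\ref{prop:fixed}, this holds if and only if $\sigma$ fixes no non-zero vector of $T_e\cK_H$ for any $\phi$-stable $H$. The subgroups $1$ and $A$ are always $\phi$-stable.

Suppose that (b) fails. Then $\fz(\fq)\cap\fp\neq0$. This space is fixed by $\sigma$ and lies in $T_e\cK_1$ by Lemma~\ref{lem:tangent}(1). So $Ke$ is not rigid.

Suppose that (a) fails. The normalisation of $\overline\Ob$ is $X_A$, so both parts of Lemma~\ref{lem:tangent} together show that $d_e\kappa$ is non-zero on $T_e\cK_A$. Since $\kappa$ is invariant under $\sigma=-\theta$, there is a non-zero fixed vector in $T_e\cK_A$. Again $Ke$ is not rigid.

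Suppose that (a) and (b) hold. For each $H$, the finite map $X_H\to X_A$ is \'etale in codimension one. By purity of the branch locus it is \'etale over the smooth locus of $X_A$. Hence $X_H$ is smooth in codimension two, and Lemma~\ref{lem:tangent}(1) gives $T_e\cK_H\subseteq\fz(\fq)\subseteq\fk$. As $\sigma=-1$ on $\fk$, the orbit $Ke$ is rigid.

(2) This follows from (1) and the reduction in \cite{BH}, which we recall. The space $\fp$ is a finite union of Jordan classes, indexed by the $K$-conjugacy classes of pairs $(\fl,\mathcal O)$ with $\mathcal O$ an arbitrary nilpotent orbit of $K_L=(K\cap L)^\circ$ in $[\fl,\fl]\cap\fp$. Each class is irreducible and lies in a rank variety \cite[Ch.~39]{TY}. So each sheet contains a unique dense class.

Take $x$ in the class of $(\fl,\mathcal O)$, with $\g^{x_s}=\fl$ and $x_n\in\mathcal O$. Near $(1,x_n)$, the map \eqref{eq:luna} pulls the rank variety through $x$ back to $K\times(\fz\cap\fp)\times V$, where $V$ is the rank variety of $[\fl,\fl]\cap\fp$ containing $\mathcal O$. The class itself pulls back to $K\times(\fz\cap\fp)\times\mathcal O$. Hence the class is dense in a sheet exactly when $\mathcal O$ is rigid.
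\end{proof}

\begin{remark}\label{rem:explicit}
In classical types, condition (a) says that consecutive parts of the Jordan type of $e$, padded with a zero, differ by at most one \cite{KP}. In exceptional types it holds exactly for the rigid orbits of $\g$ and for the following seven orbits \cite{Fu}:
\begin{gather*}
2A_1,\ A_2+A_1,\ A_2+2A_1\ \text{ in }E_6,\qquad A_2+A_1,\ A_4+A_1\ \text{ in }E_7,\\
A_4+A_1,\ A_4+2A_1\ \text{ in }E_8 .
\end{gather*}
Condition (b) is vacuous when $\fq$ is semisimple. In type $A$, an inner involution acts trivially on $\fz(\fq)$ and an outer one acts by $-1$. For instance, $0$ is the only rigid orbit for the pair $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$, in agreement with \cite{Bu} and \cite[Theorem~C(3)]{ACEST}.
\end{remark}

\section{The Dixmier map}\label{sec:dixmier}

\subsection{Quantising the embedding}
Fix $H\le A$ and write $B=B_H$. Filter $U(\g)$ so that $\g$ has degree $2$. An element $n\in N_A(H)$ acts on $\Ob_H$ by the deck transformation $gG_H\mapsto gn^{-1}G_H$. We use the following results of Losev \cite[\S\S3--5]{Lo22}; see also \cite{LMM}.
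\begin{enumerate}
\item[(Q1)] There is a filtered algebra $\cA$, containing $\C[B]$ as a central subalgebra, with $\gr\cA=\C[\cX]$. Its fibres $\cA_b$ are filtered quantisations of $R_H$, and every filtered quantisation is one of them. The comoment map lifts uniquely to a homomorphism from $U(\g)$ to $\cA$, and likewise to each $\cA_b$.
\item[(Q2)] The action of $N_A(H)$ extends compatibly to $\cX$ and to $\cA$, and the two resulting actions on $B$ coincide.
\item[(Q3)] Let $(L,0)$ be a datum with subgroup $H$, and let $c\colon\fz\to B$ be as in the proof of Proposition~\ref{prop:induced}. Then $\cA_{c(z)}$ is the algebra of global differential operators on $G/P$, twisted by $z$ and by half-forms.
\end{enumerate}

Let $I_H(b)$ be the kernel of $U(\g)\to\cA_b$. It is completely prime and has a central character, so it is primitive. In the situation of (Q3) it is the ideal induced from $z$, with infinitesimal character $z+\rho_L$, where $\rho_L$ is the half-sum of the positive roots of $L$. The \emph{Dixmier map} of a sheet $S=G\cK_H$ is the rule
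\[
G\,\eps_H(b)\longmapsto I_H(b).
\]

Let $\cE$ be the variety of one-dimensional representations of $U(\g,e)$. The group $Q$ acts on it through $A$.

\begin{proposition}\label{prop:quantum}
There is a closed embedding $\xi\colon B\to\cE$ such that, for $b,b'\in B$:
\begin{enumerate}
\item $\xi(nb)=n\,\xi(b)$ and $\eps_H(nb)=n\,\eps_H(b)$ for all $n\in N_A(H)$;
\item if $I_H(b)=I_H(b')$, then $\xi(b')\in A\,\xi(b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The composite $B\to\g/\!/G$ of $\eps_H$ with the adjoint quotient is graded. Its zero fibre is a point, by Theorem~\ref{thm:embedding} and the fact that $e$ is the only nilpotent element of $\cK$. So this map is finite. By Proposition~\ref{prop:section}(2), $\mu\colon\cX\to\g$ lies over it, so $\mu$ is finite too. Thus $\cA$ is a Harish-Chandra $U(\g)$-bimodule.

We apply the restriction functor $M\mapsto M_\dagger$ from Harish-Chandra bimodules to $Q$-equivariant $U(\g,e)$-bimodules \cite{Gi,Lo11}. It is exact and monoidal, it sends $U(\g)$ to $U(\g,e)$, and $\gr M_\dagger$ is the restriction of $\gr M$ to $\Sigma$. We obtain a $Q$-equivariant homomorphism of filtered algebras $U(\g,e)\to\cA_\dagger$, whose associated graded map is
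\[
\mu^*\colon\C[\Sigma]\longrightarrow\C[Z]=\C[A/H]\otimes\C[B].
\]
The part of $\cA_\dagger$ of filtration degree $0$ is the algebra of functions $\C[A/H]$, and $\C[B]$ is central in $\cA_\dagger$. Multiplication therefore gives an isomorphism $\C[A/H]\otimes\C[B]\cong\cA_\dagger$.

We thus have a $Q$-equivariant morphism $(A/H)\times B\to\cE$, which we write as $(aH,b)\mapsto a\,\xi(b)$. The homomorphism $U(\g,e)\to\C[B]$ defining $\xi$ has associated graded map $\eps_H^*$, which is surjective by Theorem~\ref{thm:embedding}. So $\xi$ is a closed embedding.

By (Q2), an element $n\in N_A(H)$ acts on both $Z$ and $\Spec\cA_\dagger$ by $(aH,b)\mapsto(an^{-1}H,nb)$. It preserves the classical and quantum comoment maps, by their uniqueness. This proves (1).

By exactness, $I_H(b)_\dagger$ is the kernel of $U(\g,e)\to(\cA_b)_\dagger=\C[A/H]$. This is the intersection of the kernels of the representations in $A\,\xi(b)$, which proves (2).
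\end{proof}

\subsection{Injectivity on a sheet}
Recall that $H\le A$ is \emph{pronormal} if any two conjugates of $H$ are already conjugate in the subgroup which they generate.

\begin{lemma}\label{lem:pronormal}
The subgroup of a sheet is pronormal.
\end{lemma}

\begin{proof}
We may assume that $\g$ is simple. Normal subgroups and maximal subgroups are pronormal. By Table~\ref{table}, this leaves the subgroup generated by two disjoint transpositions in $S_4$ or $S_5$. Given two such subgroups, we can conjugate one of them, inside the group they generate, so that both lie in a common $2$-group. They then coincide, since a $2$-subgroup of $S_4$ or $S_5$ contains at most two transpositions.
\end{proof}

\begin{proof}[Proof of Theorem~E]
Part (1) is Proposition~\ref{prop:quantum}. For (2), let $H$ be the subgroup of $S$. We show that each of the conditions
\[
G\,\eps_H(b)=G\,\eps_H(b')\qquad\text{and}\qquad I_H(b)=I_H(b')
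\]
is equivalent to $b'\in N_A(H)b$. If $b'\in N_A(H)b$, then both hold, by Proposition~\ref{prop:quantum}(1) and (Q2).

Conversely, suppose that $I_H(b)=I_H(b')$. Then $\xi(b')=a\,\xi(b)$ for some $a\in A$. The stabiliser of $\xi(b')$ contains both $H$ and $aHa^{-1}$. By Lemma~\ref{lem:pronormal} it contains an element $g$ such that $n=ga$ normalises $H$. Hence $\xi(b')=n\,\xi(b)=\xi(nb)$, and $b'=nb$ because $\xi$ is injective. The same argument applies to $\eps_H$, using Proposition~\ref{prop:section}(2) and Theorem~\ref{thm:embedding}.
\end{proof}

\begin{remark}
Losev's orbit method map $\g/G\to\operatorname{Prim}U(\g)$ sends the orbit of $x\in\cK$ to $I_H(b)$, where $H=A_x$ and $x=\eps_H(b)$. He proved that it is injective in classical types \cite{Lo22}. The singular sheet shows that it is not injective in type $G_2$.

Take $\Ob=G_2(a_1)$, and let $\cA_0$ be the quantisation of $R_1$ over $0\in B_1$. By (Q2) it carries an action of $A=S_3$. For $H=S_2$ or $S_3$, the invariant algebra $\cA_0^H$ quantises $R_H$, so it is the fibre over some $b_H\in B_H$. Clearly $I_{S_2}(b_{S_2})=I_{S_3}(b_{S_3})$.

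The subgroups $S_2$ and $S_3$ belong to the rank one sheets with data $(A_1,0)$ and $(\widetilde A_1,0)$. By (Q3) for the second of these, the infinitesimal character of the ideal pairs to $1$ with the coroot of some short root. If $b_{S_2}$ were $0$, this character would be half of a long root, for which all such pairings lie in $\{0,\pm\frac32\}$. Hence $b_{S_2}\ne0$. Thus $\eps_{S_2}(b_{S_2})$ has stabiliser $S_2$, whereas $\eps_{S_3}(b_{S_3})$ has stabiliser $S_3$. These points lie in different adjoint orbits and give the same ideal.
\end{remark}

\end{document}
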